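\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{questions}{Questions}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\cU{\mathcal{U}} \def\cW{\mathcal{W}}
\def\wa{\mathsf{a}} \def\wb{\mathsf{b}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{Id}}

\begin{document}
\title{Realization of ergodic systems\\ by conservative $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on any compact connected manifold of dimension at least three, every aperiodic ergodic system whose block entropies are $O(n/\log^4 n)$ is isomorphic to an ergodic component, of almost full volume, of a conservative $C^1$-diffeomorphism close to the identity. The proof combines a hierarchical description of the orbits with a logarithmic bound on the cost of permuting small cubes by an incompressible flow.
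\vskip 2mm

\begin{description}
\item[\bf Key words:] Conservative diffeomorphism, smooth realization, spectral decomposition, zero entropy, cutting and stacking.
\item[\bf MSC 2020:] 37A05, 37A35, 37C05, 37C20, 37C40.
\end{description}
\end{abstract}

\section{Introduction}
The spectral decomposition of Smale~\cite{smale} and Bowen~\cite{bowen} has a measurable counterpart for conservative dynamics, due to Pesin~\cite{pesin}:

\begin{theorem*}[Pesin's decomposition theorem]
Let $f$ be a $C^2$-diffeomorphism of a compact manifold which preserves a smooth volume. Up to a null set, the points with no zero Lyapunov exponent form a countable union of ergodic components of positive volume. Each component is a disjoint union $\Lambda_1\cup\dots\cup\Lambda_\ell$ of cyclically permuted sets on which $f^\ell$ is Bernoulli.
\end{theorem*}

Let $M$ be a compact connected boundaryless manifold with a volume form $\omega$ of total mass $1$, and let $\diff^1_\omega(M)$ be the space of $C^1$-diffeomorphisms which preserve $\omega$. Abdenur and Crovisier~\cite{ac} extended the topological decomposition to the locally maximal chain-transitive sets of generic diffeomorphisms, and deduced that a generic element of $\diff^1_\omega(M)$ is topologically mixing. On the measurable side, a generic conservative diffeomorphism with no dominated splitting has all its exponents equal to zero almost everywhere~\cite{acw}, so that Pesin's theorem gives no model there. Our aim is to find which systems can replace the Bernoulli pieces.
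\medskip

This is a form of the realization problem, which goes back to von Neumann~\cite{vn}: which ergodic systems are isomorphic to a diffeomorphism of a compact manifold endowed with a smooth, or absolutely continuous, invariant measure? The entropy has to be finite~\cite{kushnirenko}. This is sufficient for homeomorphisms of the torus~\cite{lt}, and no condition is needed on non-compact surfaces~\cite{aow}. For diffeomorphisms of compact manifolds, the published constructions that we know give particular families, such as Bernoulli shifts~\cite{katok} or the systems produced by the Anosov--Katok method~\cite{ak,fw}. The recent preprint~\cite{openai} gives a system of zero entropy with no $C^\infty$ model preserving a smooth positive density.

We show that, in class $C^1$, a bound on the complexity is enough. Let $(Y,\mu,S)$ be an invertible ergodic system on a non-atomic Lebesgue space. We say that it has \emph{slow complexity} if it has a finite generating partition and, for each $n$ which is a power of $2$, a non-empty set $\cW_n$ of names of length $n$, such that
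\begin{equation}\label{e.slow}
\sum_{n=2^k}\bigg(1-\mu(\cW_n)+\sqrt{\frac{\log\#\cW_n}{n}}\;\bigg)<\infty .
\end{equation}
This holds in each of the following cases, where $\varepsilon>0$ is arbitrary:
\begin{itemize}
\item[--] $S$ is a subshift with at most $\exp(n/\log^{2+\varepsilon}n)$ words of length $n$, for $n$ large;
\item[--] the entropy $H_n$ of the names of length $n$ is $O(n/\log^{3+\varepsilon}n)$.
\end{itemize}
(In the second case, take the names of measure at least $\exp(-n/\log^{2+\varepsilon/2}n)$ and use Markov's inequality.) Since zero entropy means $H_n=o(n)$, what is required beyond zero entropy is a logarithmic rate. No assumption is made on the structure of $S$.

\begin{theorem}\label{t.main}
Assume that $\dim M\geq 3$ and let $(Y,\mu,S)$ have slow complexity. For any $\delta>0$ and any neighborhood $\cU$ of the identity in $\diff^1_\omega(M)$, there exist $f\in\cU$ and an invariant Borel set $\Lambda$ of volume larger than $1-\delta$ such that $f_{|\Lambda}$, endowed with the normalized volume, is isomorphic to $S$.
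\end{theorem}

The diffeomorphism $f$ is $C^\infty$ outside a hypersurface. The construction is local, so it can be carried out densely wherever there is no domination:

\begin{theorem}\label{t.dense}
Assume that $\dim M\geq 3$ and let $(Y,\mu,S)$ have slow complexity. Any element of $\diff^1_\omega(M)$ without dominated splitting is a limit of diffeomorphisms $f$ having an ergodic component of positive volume which is a disjoint union $\Lambda_1\cup\dots\cup\Lambda_\ell$ of cyclically permuted sets, on each of which $f^\ell$ is isomorphic to $S$.
\end{theorem}

As in~\cite{aow}, we realize a cutting and stacking procedure geometrically. As in Bowen's horseshoe of positive measure~\cite{bowen-horseshoe}, we leave gaps whose relative sizes are summable. The difficulty is to keep the derivative bounded. In order to arrange the names of length $n$ we have to permute almost exponentially many cubes, in a time which is a small fraction of $n$. Exchanging neighboring cubes, as in~\cite{shnirelman}, takes a time which is a power of their number. Logarithmic times are known for mixing by incompressible flows~\cite{acm,ez,yz}, but here each cube has to be brought rigidly to a prescribed place. The core of the paper is a permutation lemma which does this in logarithmic time (section~\ref{s.permutation}). It uses the smoothing of a linear map on the sphere, an idea of Katok~\cite{katok}, and the edge-coloring argument of Bene\v{s}' switching networks~\cite{benes}.
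\medskip

These results fall short of a complete solution of the realization problem in class $C^1$. The set $\Lambda$ does not have full volume, condition~\eqref{e.slow} is stronger than zero entropy, and surfaces are not covered. In particular we leave open:

\begin{questions}\text{ }
\begin{itemize}
\item[1)] Can one take $\Lambda=M$ in theorem~\ref{t.main}?
\item[2)] Is every ergodic system of finite entropy an ergodic component of positive volume of some conservative $C^1$-diffeomorphism?
\end{itemize}
\end{questions}

\section{The blocks of an ergodic system}\label{s.blocks}
Let $(Y,\mu,S)$ have slow complexity. We identify each $y\in Y$ with the bi-infinite sequence of its symbols. We describe $y$ by nested intervals of $\ZZ$, separated by margins of prescribed lengths. The margins will be the times spent by the diffeomorphism in rearranging cubes.

\paragraph{\bf 2.1\quad Blocks and words.}
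The description depends on an integer $\ell\geq 2$ and on positive integers $\tau_j^-,\tau_j^+$, $j\geq 0$. Let $\tau_j=\tau_j^-+\tau_j^+$, let $t_0$ be the power of $2$ in $[1000\ell,2000\ell)$, and let $t_j=2^jt_0$. We assume that
\begin{equation}\label{e.margins}
\gcd(\tau_0,\ell)=1,\qquad \sum_{j\geq 0}\tau_j/t_j\leq 10^{-4}.
\end{equation}
A \emph{hierarchy} is a family of intervals of $\ZZ$, called \emph{$j$-blocks} for $j\geq 0$, with the following structure. The $0$-blocks have length $\ell$ or $0$ (an empty block still has a position). The \emph{extension} of a $j$-block is obtained by adding $\tau_j^-$ integers on its left and $\tau_j^+$ on its right. The extensions of the $j$-blocks are pairwise disjoint, each of them lies in a $(j+1)$-block, and each $(j+1)$-block is the union of those it contains.

\begin{proposition}\label{p.blocks}
One can associate to almost every $y$ a hierarchy, and to each of its $j$-blocks a label, called a \emph{$j$-word}, in a measurable way which commutes with the shift. The following properties hold for a universal constant $C_0$.
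\begin{itemize}
\item[1)] There are two $0$-words $\wa,\wb$, for the blocks of length $\ell$ and $0$. The word of a $(j+1)$-block determines the list of the words of the $j$-blocks it contains, and this list has at most $C_0$ terms. A $j$-word $w$ determines the length $|w|$ of its block, and $|w|\leq C_0t_j$.
\item[2)] Let $\varphi(w)$ be the probability that a block with word $w$ starts at $0$. Then $\varphi(\wa),\varphi(\wb)\leq 1/\ell$. For $j\geq 1$, the sum of $\varphi$ over the $j$-words is at most $4/t_j$.
\item[3)] The number of $j$-words is at most $N_j:=\#\cW_{16t_j}\cdot\exp(C_0\log^2t_j)$.
\item[4)] Almost surely, $0$ belongs to a $j$-block for every large $j$. The word of this block and the position of $0$ in it form the \emph{$j$-address} of $y$. The sequence of addresses determines $y$.
\end{itemize}
\end{proposition}

The rest of this section proves the proposition. Let $j_0$ be the smallest integer such that $2^{j_0}\geq 2\ell$, and let $T=t_{j_0}/100$. The blocks of level at least $j_0$ are read from $y$, and the others are filled in afterwards.

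\paragraph{\bf 2.2\quad Markers.}
For each $j\geq j_0$, there is a name of length $2t_j$ and of positive measure which has no period smaller than $t_j$. Otherwise, by the Fine--Wilf theorem, consecutive names of length $2t_j$ in $y$ would have the same smallest period, and almost every $y$ would be periodic. We fix such a name. Its occurrences in $y$ are at least $t_j$ apart, and by ergodicity they are unbounded on both sides.

If $x<x'$ are consecutive occurrences, the integers $x,x+t_j,x+2t_j,\dots$ which do not exceed $x'-t_j$ are called \emph{candidates of level $j$}. The gaps between candidates belong to $[t_j,2t_j)$. Note that the candidates in an interval are determined by the first of them and by the name of $y$ on the $3t_j$-neighborhood of the interval.

The \emph{zone} of a candidate $x$ of level $j$ is the interval
$$\Big[x-\sum_{i=j_0}^j\tau_i^+,\;x+\sum_{i=j_0}^j\tau_i^-\Big),$$
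whose length $W_j$ is at most $10^{-4}t_j$. A candidate is a \emph{marker} if its zone is at distance at least $T$ from the zones of all markers of higher level. This recursive definition makes sense almost surely. Indeed the status of $x$ can only depend on the candidates of level $k$ which lie within distance $R_k=\sum_{i=j_0}^k(2W_i+T)$ of $x$. Since $\sum R_k/t_k<\infty$, the Borel--Cantelli lemma shows that there are such candidates for only finitely many $k$.

For $j\geq j_0$, consider the gap between the zones of two consecutive markers of level at least $j$. Its length is at least $T$. It is at most $3t_j$, since otherwise it would contain another marker of level $j$. We enlarge it by $\sum_{i=j_0}^{j-1}\tau_i^-$ on the left and by $\sum_{i=j_0}^{j-1}\tau_i^+$ on the right, and call the result a $j$-block. These intervals are nested as required. Their extensions have length at most $4t_j$, and each $(j+1)$-block contains at most nine $j$-blocks.

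\paragraph{\bf 2.3\quad Blank blocks.}
A $j$-block, $j\geq j_0$, is \emph{typical} if it contains some $x$ such that the name of $y$ on $[x-8t_j,x+8t_j)$ belongs to $\cW_{16t_j}$. The probability that $0$ lies in a non-typical $j$-block is at most $1-\mu(\cW_{16t_j})$, which is summable. Hence every non-typical block is contained in a non-typical block of maximal level.

Inside each of these maximal blocks, we discard the blocks of lower level and subdivide again, down to level $j_0$, by a rule which only depends on the length. A $(j+1)$-block of length at most $4t_j$ is the extension of a single $j$-block. A longer one is cut in the middle into two extensions of $j$-blocks. The extensions of $j$-blocks still have length at most $4t_j$, and the $j_0$-blocks still have length at least $T$. The maximal non-typical blocks, and the new blocks inside them, are called \emph{blank}.

Two adjacent extensions of $i$-blocks meet either at a marker of level $i$ or at one of the new cuts. These points have frequency at most $2/t_i$. Summing over $i\geq j$, we see that the $j$-blocks have frequency at most $4/t_j$.

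\paragraph{\bf 2.4\quad The first levels.}
We subdivide a $j_0$-block of length $n\in[T,4t_{j_0}]$, again by a rule which only depends on $n$. For $2\leq j\leq j_0$, each $j$-block will contain exactly two $(j-1)$-blocks. The margins of levels $1,\dots,j_0-1$ occupy $\sum 2^{j_0-j}\tau_j\leq T/100$ integers. The remaining length $n'\geq T/2\geq 5\ell\,2^{j_0}$ has to be shared among $2^{j_0-1}$ blocks of level $1$.

By~\eqref{e.margins} we have $\tau_0\leq\ell/5$, and we can write
$$n'=k(\ell+\tau_0)+k'\tau_0,\qquad 0\leq k'<\ell+\tau_0 .$$
Then $k\geq 2^{j_0}$ and $k+k'\leq 10^4\cdot 2^{j_0}$. We take $k$ blocks of level $0$ and length $\ell$, and $k'$ empty ones, and we distribute their extensions as evenly as possible among the $1$-blocks.

For $1\leq j<j_0$, the $j$-blocks have frequency at most $2^{j_0-j}\cdot 4/t_{j_0}=4/t_j$. The empty blocks have frequency at most $8\ell/t_{j_0}\leq 1/\ell$. This gives item 2).

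\paragraph{\bf 2.5\quad The number of words.}
The word of a block records its length and the list of the words of its sub-blocks. For a block of level $j\geq j_0$ which is not blank, it also records the name of $y$ on the block. Item 1) is then clear.

For $j<j_0$ there are at most $4t_{j_0}2^{j_0}$ words, which is less than a fixed power of $t_0$. The word of a blank block is determined by its length. The word of any other $j$-block is determined by:
\begin{itemize}
\item[--] an element of $\cW_{16t_j}$, which gives the name on the $4t_j$-neighborhood of the block;
\item[--] the positions of the two ends of the block with respect to this name;
\item[--] for each $j_0\leq i<j$, the position of the first candidate of level $i$ in the block.
\end{itemize}
Indeed these data determine the candidates of lower level in the block, then the markers, then the sub-blocks which are typical. This gives item 3).

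The integers which are not in a $j$-block have frequency at most $\sum_{i\geq j}4\tau_i/t_i$, which tends to $0$. Those within a fixed distance of the end of a $j$-block have frequency $O(1/t_j)$. So the blocks which contain $0$ exhaust $\ZZ$ almost surely. They are not blank for $j$ large, and their words give the sequence $y$. This proves item 4) and the proposition.\qed

\section{A permutation lemma with cost control}\label{s.permutation}
We measure a conservative diffeomorphism by the time that a Lipschitz flow needs to produce it.

\begin{definition}
Let $U\subset\RR^d$ be open. A diffeomorphism has \emph{cost at most $L$ in $U$} if it is the time-$L$ map of a divergence-free vector field $X_t$, smooth in space, piecewise continuous in time, supported in a compact subset of $U$, and such that $\|DX_t\|\leq 1$.
\end{definition}

The cost is invariant by homotheties and subadditive under composition. For a product of maps whose fields have disjoint supports, it is at most the largest of the costs. Given $\delta\in(0,1/2)$, the \emph{core} of a cube is the concentric closed cube whose sides are $1-\delta$ times as long.

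\begin{theorem}[\bf Permutation lemma with cost control]\label{t.permutation}
For $d\geq 3$, there exist $C>0$ and an open cube $Q\supset[0,1]^d$ with the following property. Divide $[0,1]^d$ into $m^d$ equal cells, $m\geq 2$, and let $\delta\in(0,1/2)$. For any permutation $\sigma$ of the cells, there is a diffeomorphism of cost at most $C\delta^{-1}\log m$ in $Q$ which sends the core of each cell $c$ isometrically onto the core of $\sigma(c)$.
\end{theorem}

The factor $\log m$ cannot be improved, since $\sigma$ may send adjacent cells far apart.

\subsection{Elementary moves}
A divergence-free field on a contractible domain has a primitive, which is a $(d-2)$-form. Cutting off this primitive localizes the field. Hence a closed cube can be translated along a path at finite cost, in any neighborhood of the region it sweeps. Also, any smooth embedding of a closed cube into $\RR^d$ with Jacobian $1$ is isotopic to the inclusion through such embeddings, by the Alexander trick. It thus extends to a diffeomorphism of finite cost.

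\begin{lemma}\label{l.exchange}
Consider the two adjacent unit cubes which form the box $[-1,1]\times[-\frac12,\frac12]^{d-1}$. There is a diffeomorphism of cost at most $C/\delta$ which acts on their cores as $(x_1,x_2,z)\mapsto(-x_1,-x_2,z)$. Its field is bounded by $C$ and vanishes within distance $\delta/C$ of the boundary of the box.
\end{lemma}
\begin{proof}
Let $\nu=(x_1^p+(2x_2)^p)^{1/p}$, where $p$ is an even integer of order $1/\delta$, large enough so that $\delta/2\leq\nu\leq 1-\delta/4$ on the cores. The Hamiltonian flow of $\nu^2/2$ in the plane is homogeneous. So all its non-trivial orbits have the same period, which is at most $4$. As the flow commutes with $-\id$, it coincides with $-\id$ at half of the period.

We multiply its field by a function of $\nu$ which equals $1$ on $[\delta/2,1-\delta/4]$ and vanishes outside $[\delta/4,1-\delta/8]$, and by a similar cut-off function of $z$. The result is divergence-free. Since $|D^2\nu|\leq Cp/\nu$, its derivative is at most $C/\delta$.
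\end{proof}

We now introduce a space on which a hyperbolic linear map can be reached by an isotopy. Let $D$ be an even integer, to be fixed later, and let $N=Dm$. Let $\TT=\RR^2/N\ZZ^2$ and let $P$ be its quotient by $-\id$. Near the four singular points of $P$ we use the area-preserving charts given in polar coordinates by $(r,\theta)\mapsto(r/\sqrt2,2\theta)$. This makes $P$ a smooth sphere with a smooth area form, which we identify with a round sphere by Moser's theorem~\cite{moser}.

After the homothety of ratio $1/m$, the product $P\times[-m,2m]^{d-2}$ does not depend on $m$. We embed it once and for all in $\RR^d$, with Jacobian $1$, as the product of a spherical shell and a cube. Costs are measured through this embedding. This is where $d\geq 3$ is needed.

The unit squares with integer vertices tile $P$, and the singular points are among their corners. Their products with the unit cubes of $[0,m]^{d-2}$ are the \emph{cells} of the model. The cells over a same unit cube form a \emph{slice}. The matrix
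$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2&1\end{pmatrix}=\begin{pmatrix}5&2\\2&1\end{pmatrix}$$
permutes the centers of the squares, hence it permutes the cells of each slice. We call \emph{elementary} the following permutations:
\begin{itemize}
\item[--] the products of disjoint transpositions of adjacent cells of a same slice;
\item[--] the permutations induced, in all the slices at once, by $A$ and by $A^{-1}$.
\end{itemize}

\begin{lemma}\label{l.elementary}
Each elementary permutation is realized at cost $C/\delta$ by a diffeomorphism which sends each core isometrically, in the flat coordinates, onto the core of the image cell.
\end{lemma}
\begin{proof}
The charts at the singular points are homogeneous of degree one. So a field $X$ which vanishes within distance $r$ of these points has derivative at most $C(\|DX\|+\|X\|/r)$ in the charts. The first case then follows from lemma~\ref{l.exchange}.

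For the second case it is enough to treat the shear $G(x,y)=(x+2y,y)$ on $P$. The other shear is similar, and a field on $P$ extends to the model after multiplication by a cut-off function of the other coordinates.

The map $G$ fixes the singular points, and near each of them it is the time-one map of the Hamiltonian $y^2$. We work in the rescaled picture. Let $H$ be a fixed function on $P$ which equals $y^2$ near each singular point and is smooth elsewhere, and let $\phi$ be its time-one map. Then $G\circ\phi^{-1}$ is the identity near the singular points. It is thus a fixed smooth area-preserving diffeomorphism of the sphere, and it has finite cost by the theorems of Smale~\cite{smale-sphere} and Moser. In the charts, $H$ is homogeneous of degree two. So we can cut it off in arbitrarily small neighborhoods of the singular points and keep its $C^2$-norm bounded. This gives a smooth map $G'$ of bounded cost which coincides with $G$ on all the cores.

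It remains to undo the shearing of the cores. In the original scale, let $\beta$ be a smooth odd $1$-periodic function such that $\beta(y)=\frac12-y$ on $[\delta/2,1-\delta/2]$, $\beta=0$ on $[-\delta/4,\delta/4]$, $|\beta|\leq 1$ and $|\beta'|\leq C/\delta$. The field $2\beta(y)\partial_x$ is defined on $P$, and its time-one map has cost at most $C/\delta$. The composition of $G'$ with this map acts on the core centered at $(x_0,y_0)$ as the translation by $(2y_0,0)$.
\end{proof}

\subsection{The selection of the paths}
The next lemma is Bene\v{s}' routing argument~\cite{benes}, stated for points of the square.

\begin{lemma}\label{l.net}
Let $a_i,a'_i\in[0,1)$, $i\in I$, be two finite families, each having at most $n$ terms in every dyadic interval of length $2^{-r}$. Then there exist $z_i\in[0,1)$ such that, for $0\leq k\leq r$, every dyadic rectangle of size $2^{k-r}\times 2^{-k}$ contains at most $n$ of the points $(a_i,z_i)$ and at most $n$ of the points $(a_i',z_i)$.
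\end{lemma}
\begin{proof}
We choose the binary digits of the $z_i$ one after the other. Assume that $k<r$ digits have been chosen and that the conclusion holds for $k$. Consider the indices $i$ which share the same first $k$ digits. We see each of them as an edge of a bipartite multigraph, joining the dyadic interval of length $2^{k+1-r}$ which contains $a_i$ to the one which contains $a'_i$. The degrees are at most $2n$. By K\"onig's theorem the edges can be properly colored with $2n$ colors. The next digit is $0$ for the first $n$ colors and $1$ for the others.
\end{proof}

\begin{proposition}\label{p.paths}
One can choose $D$ such that, in each slice, any permutation of the $m^2$ cells of the square $[m,2m]^2$ is the restriction of a product of $O(\log m)$ elementary permutations. The places of the factors $A^{\pm1}$ in this product only depend on $m$.
\end{proposition}
\begin{proof}
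Let $e^s,e^u$ be orthonormal eigenvectors of $A$, with eigenvalues $\lambda^{-1}<1<\lambda$, and let $x^s,x^u$ be the corresponding coordinates. There is $c>0$ such that $|n^sn^u|\geq c$ for every $n\in\ZZ^2\setminus\{0\}$. A rectangle whose sides are parallel to $e^s,e^u$ is sent by some power of $A$ to a rectangle with bounded ratio of sides. Hence it contains at most $C(1+\text{area})$ points of $\ZZ^2$, and at least one if its area is larger than a constant $C'$.

We use a large constant $K$. It is fixed in the last step, before $D$.

\paragraph{\rm\emph{Moving the cells apart.}}
Choose $\Gamma>6$ with $6K/\Gamma<c$, and $k$ with $\Gamma m\leq\lambda^k<\lambda\Gamma m$. We claim that, if $D$ is large, $A^k$ sends the centers of the $m^2$ cells to $K$-separated points of $P$.

Otherwise there is a non-zero integer vector $v$, which is the sum or the difference of two centers, such that $A^kv=w+Nn$ with $w,n\in\ZZ^2$ and $|w|\leq K$. Note that $|v|\leq 6m$. If $n=0$, then $w\neq0$ and $|w^sw^u|\leq 6K/\Gamma<c$, which is impossible. If $n\neq 0$, then
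$$N|n^s|\leq K+1,\qquad N|n^u|\leq 6\lambda\Gamma m^2+K .$$
So $|n^sn^u|\leq (K+1)(6\lambda\Gamma+K)/D^2$, which is smaller than $c$ for $D$ large. This proves the claim.

We will begin the product with $A^k$ and end it with $A^{-k}$. It remains to send a $K$-separated family of centers $x_i$ to another one $x'_i$. We lift these points to $\TT$.

\paragraph{\rm\emph{Paths which do not accumulate.}}
Let $L=2C'N^2/K$. Any point of $\TT$ is within distance $K$ of the segment $[0,L)e^s$. So we can choose $a_i,a'_i\in[0,1)$ such that $a_iLe^s$ and $a'_iLe^s$ are $K$-close to $x_i$ and $x_i'$ in $\TT$. Let $r$ satisfy $L/K\leq 2^r<2L/K$. By the separation, lemma~\ref{l.net} applies with a universal constant $n$, and gives numbers $z_i$. Let $t_*$ satisfy $L/K\leq\lambda^{t_*}<\lambda L/K$, and for $0\leq t\leq t_*$ put
$$p_i(t)=A^t(a_iLe^s+z_iKe^u),\qquad p'_i(t)=A^t(a'_iLe^s+z_iKe^u).$$
The points $p_i(0),p_i'(0)$ are $2K$-close to $x_i,x_i'$ in $\TT$, and $p_i(t_*)$ is $K$-close to $p'_i(t_*)$.

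We claim that each ball of radius $K$ in $P$ contains a bounded number of points $p_i(t)$, with a bound which does not depend on $K,D,m,t$. In $\RR^2$ these points lie in a rectangle of sides $\lambda^{-t}L\geq K/\lambda$ and $\lambda^tK\geq K$, whose area is $2C'N^2$. Hence only a bounded number of lifts of the ball meet this rectangle. For the points in one lift, $(a_i,z_i)$ belongs to a rectangle of size $(2K\lambda^t/L)\times 2\lambda^{-t}$. It is covered by a bounded number of the dyadic rectangles of lemma~\ref{l.net}, and the claim follows. The same holds for the $p_i'(t)$.

We have thus obtained a sequence of $O(\log m)$ configurations
$$(x_i),\ (p_i(0)),\ \dots,\ (p_i(t_*)),\ (p'_i(t_*)),\ \dots,\ (p'_i(0)),\ (x'_i).$$
Each one has a bounded number of points in any $K$-ball. It is obtained from the previous one by $A$, by $A^{-1}$, or by moving the points by at most $2K$.

\paragraph{\rm\emph{From points to cells.}}
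A $K$-ball contains a number of cells of order $K^2$. So, if $K$ is large, we can choose for each configuration, one after the other, distinct cells within distance $K$ of its points. For the first and the last configurations we take the cells centered at $x_i$ and $x_i'$.

Apply $A$, $A^{-1}$ or the identity to the cells of one configuration. We get distinct cells $c_i$ which are $CK$-close to the cells $c'_i$ of the next configuration. For $K$ large we can also choose distinct cells $c_i''$, within distance $CK$ of $c'_i$, which belong to neither family. The disjoint transpositions $(c_i\;c_i'')$, followed by the disjoint transpositions $(c_i''\;c_i')$, send each $c_i$ to $c'_i$.

Each of these transpositions is a product of $O(K)$ transpositions of adjacent cells located within distance $CK$. They can be divided into a bounded number of classes, inside which these neighborhoods are disjoint. Therefore each change of configuration requires a bounded number of elementary permutations. We add identity factors so that this number is always the same.
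\end{proof}

\subsection{Proof of theorem~\ref{t.permutation}}
By K\"onig's theorem, any permutation of a product $E\times F$ of finite sets is the composition of three permutations, where the first and the last only change the coordinate in $E$, and the second only changes the coordinate in $F$. By induction, $\sigma$ is the composition of $2d-1$ permutations, each of which changes a single coordinate. Up to relabeling the coordinates, it is thus enough to treat a permutation which preserves the last $d-2$ of them.

The rescaled piece $[m,2m]^2\times[0,m]^{d-2}$ of the model is the image of $[0,1]^d$ by an embedding with Jacobian $1$ which does not depend on $m$. We extend this embedding to a diffeomorphism $\Phi$ of finite cost. Proposition~\ref{p.paths} applies to all the slices simultaneously. With lemma~\ref{l.elementary}, it gives a diffeomorphism $h$ of cost $C\delta^{-1}\log m$ which realizes the permutation in the model. The map $\Phi^{-1}\circ h\circ\Phi$ has the required properties.\qed

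\section{Consequences}
We now derive theorem~\ref{t.main}, and then theorem~\ref{t.dense}. To each level of the hierarchy will correspond a periodic circuit of cubes, connected to the circuits of the two adjacent levels. An orbit goes through the circuit of level $j$ during the margins of that level, and the permutation lemma is used there to direct it to its next block.

\subsection{Spreading a perturbation along a tower}
To \emph{insert} $h$ in $g$ means to replace $g$ by $g\circ h$. An inserted map does not need to be small, provided that its cost is small compared to the height of a tower over its support.

\begin{lemma}\label{l.spread}
Let $g$ be a conservative diffeomorphism and $U$ an open set such that $U,g(U),\dots,g^n(U)$ are pairwise disjoint. Assume that, in flat coordinates, $\|Dg^t-\id\|\leq\eta\leq 1/2$ on $U$ for $k$ values of $t\in[0,n)$. Let $h$ have cost at most $L\leq k$ in $U$. Then $g\circ h$ is conjugate to $g\circ h'$, where $h'$ is supported in the $k$ corresponding iterates of $U$ and
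$$\|Dh'-\id\|\leq C(L/k+\eta).$$
The conjugacy is conservative and supported in $g(U)\cup\dots\cup g^{n-1}(U)$.
\end{lemma}
\begin{proof}
Cut the flow of $h$ into $k$ equal parts, so that $h=h_k\circ\dots\circ h_1$ with $\|Dh_i-\id\|\leq CL/k$. If $t$ is the $i$-th of the given times, let $h'=g^t\circ h_i\circ g^{-t}$ on $g^t(U)$. Then $(gh')^n=(gh)^n$ on $U$. The conjugacy is $(gh')^t(gh)^{-t}$ on $g^t(U)$, for $0\leq t\leq n$, and the identity elsewhere.
\end{proof}

\subsection{The circuits}
We fix $\delta>0$ small and work in $X=\RR/\ZZ\times[0,1]^{d-1}$, where $d=\dim M$. The first coordinate is the \emph{angle} and the last one is the \emph{height}. By Moser's theorem, $X$ embeds in $M$ with constant Jacobian and with an image of volume larger than $1-\delta$. It is thus enough to build a diffeomorphism of $X$, equal to the identity near the boundary and arbitrarily $C^1$-close to the identity, for which $\Lambda$ has volume $1-O(\delta)$.

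We start from the map $R(\theta,x)=(\theta+\alpha\chi(x),x)$, where $\chi$ equals $1$ on $[\delta/2,1-\delta/2]^{d-1}$ and vanishes near the boundary, and where $\alpha$ is a badly approximable number, as small as we wish. Let $p/q$ be a convergent of $\alpha$. The integer $q$ will be taken large, and $C$ now denotes constants which depend neither on $q$ nor on $j$.

\paragraph{\bf The reservoir.}
Let $B\subset[\delta,1-\delta]^{d-2}\times[\delta,1-2\delta]$ be a box of volume $\kappa_0=1-O(\delta)$ whose sides are multiples of $1/q$. We change the rotation number of $R$ to $p/q$ over $B$, interpolating in the $1/q$-neighborhood of $B$. This changes $R$ by $O(1/q)$ in the $C^1$-topology.

The set $\RR/\ZZ\times B$ is tiled by $\ell:=\kappa_0q^d$ cubes of side $1/q$, which $R$ permutes with period $q$. We enumerate those with angle in $[0,1/q]$ so that consecutive ones are adjacent. Using lemma~\ref{l.exchange}, we insert the exchanges $(1\,2)(3\,4)\cdots$ followed by $(2\,3)(4\,5)\cdots$. This has cost at most $C$. The $\ell$ cores, of ratio $1-\delta$, now form a single cycle, along which they move isometrically.

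\paragraph{\bf The parameters.}
The integer $\ell$ determines the numbers $t_j$ and $N_j$ of section~\ref{s.blocks}. Let $v_0=q^{-d}$, and let $v_{j+1}$ be the largest number of the form $2^{-dk}v_j$ such that
\begin{equation}\label{e.volumes}
v_{j+1}\leq v_j\big/\big(N_{j+1}\,t_{j+1}^{d+1}\big).
\end{equation}
Then $\log(1/v_j)\leq C\log^3t_j+\sum_{i\leq j}\log\#\cW_{16t_i}$. We put $\delta_0=\delta$ and, for $j\geq 1$,
$$\delta_j=\Big(\frac{\log(1/v_j)}{t_j}\Big)^{1/2}+t_j^{-1/(2d)}.$$
By~\eqref{e.slow}, the sum $\sum_{j\geq1}\delta_j$ is finite and tends to $0$ as $q\to\infty$. For $j\geq 0$, let
$$\varepsilon_j=\Big(\sum_{i>j}\delta_i\Big)^{1/2},\qquad \beta_j=\frac{\delta_{j+1}}{\varepsilon_j},\qquad s_j=\frac{2^{1-\lfloor j/d\rfloor}}{q}.$$
Since $\delta_{j+1}=\varepsilon_j^2-\varepsilon_{j+1}^2$, we have $\sum\beta_j\leq 2\varepsilon_0$. Moreover $1000\kappa_0\leq t_js_j^d\leq C$, and $\beta_j/s_j$ is large when $q$ is, uniformly in $j$.

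A \emph{cell of level $j$} is a cube of volume $v_j$, and its core is taken with ratio $1-\delta_j$. The \emph{container} of level $j$ is a cube of side $C_1s_j$. In its middle lies a cube of side $4s_j$, divided into cells of level $j+1$. The constant $C_1$ is chosen so that theorem~\ref{t.permutation} permutes these cells inside the container. In the middle cube we fix two disjoint closed cubes which are unions of cells: the \emph{lower port} $Q_j$, of side $s_j$, and the \emph{upper port} $U_j$, of side $s_{j+1}$. The port $Q_j$ is also tiled by cells of level $j$.

\paragraph{\bf The motion of the containers.}
Let $K$ be a constant much larger than $C_1$. Since $\alpha$ is badly approximable, there is an integer $q_j\geq 1/(Cs_j)$ such that the angles $n\alpha$, $|n|\leq 4q_j$, are $Ks_j$-separated.

Above $B$ we stack rectangular grids in $[0,1]^{d-1}$, one for each $j\geq0$. The grid $j$ has mesh $Ks_j$, height about $\beta_j$ and horizontal sides about $1/2$. It is separated from the previous grid, or from $B$, by a vertical distance $10dC_1s_j$. All the grids have a vertical edge on a same line, which passes through the center of a top corner cube of $B$. For $q$ large they lie in the region where $R$ is the rotation by $\alpha$, and they accumulate on a single height.

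In the grid $j$ we choose a simple closed path, made of unit steps, which passes through the lowest and the highest points of the common line. We require that each of the two arcs between these points contains a fixed proportion of the grid. Then each arc has about $\beta_js_j^{1-d}$ points, up to a constant factor. Since $d\geq 3$, this is more than $1/s_j$.

The container of level $j$ follows this path. It stays above each point for a time between $q_j$ and $2q_j$, during which it is moved by $R$. It then \emph{jumps} to the next point: we insert a map of cost at most $C$ which translates it, and is supported in an $O(C_1s_j)$-neighborhood of the segment travelled. Each jump may also change the angle by at most $s_j$. There are more than $1/s_j$ jumps, so we can use this freedom to bring the container back exactly to its initial position. We have obtained a periodic orbit of translated cubes, the \emph{circuit} $j$. Its initial angle is arbitrary.

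\paragraph{\bf The doors.}
We mark two times on the circuit $j$, in the middle of its stays above the lowest and the highest points of the line. Let $\tau_j^+$ be the time from the first mark to the second, and $\tau_j^-$ the time from the second to the first. Then
\begin{equation}\label{e.times}
C^{-1}\beta_jt_j\leq\tau_j^\pm\leq C\beta_jt_j .
\end{equation}

We choose the initial angles inductively, so that the container $j$ at its upper mark and the container $j+1$ at its lower mark have the same angle. They are then at distance $O(C_1s_j)$. We insert there the \emph{door} $j+1$. This is a map of cost at most $C$, supported in a box of size $O(C_1s_j)$, which exchanges $U_j$ and $Q_{j+1}$ by translations and is the identity on $Q_j$ and $U_{j+1}$.

In the same way, the door $0$ exchanges the core of one cell of level $0$ in $Q_0$ with the core of a top corner cube of the reservoir. We take for the latter the $\lfloor q/2\rfloor$-th iterate of the one with angle in $[0,1/q]$. The door $0$ is the identity on the other cubes of the reservoir, on the other cells of $Q_0$ and on $U_0$.

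Over the support of each jump and of each door of level $j$, consider the tower formed by its first $\lfloor\sqrt{q_j}\rfloor$ iterates under $R$. Over the exchanges of the reservoir, take $\lfloor\sqrt q\rfloor$ iterates. Since $K\gg C_1$, the separation of the angles and the mesh of the grids show that all these towers are embedded and pairwise disjoint. They also show that each inserted map only meets the circuits in the containers on which it was designed to act.

By~\eqref{e.times}, the sum $\sum\tau_j/t_j$ is at most $C\varepsilon_0$, which is small for $q$ large. The durations of the stays allow $\tau_0$ to be any integer in an interval $[n,2n]$ with $n\geq\ell^{1/2}$. We take it to be a prime which does not divide $\ell$. Then~\eqref{e.margins} holds and proposition~\ref{p.blocks} applies. From now on we only consider the words $w$ such that $\varphi(w)>0$.

\subsection{Proof of theorem~\ref{t.main}}

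\paragraph{\bf The cells of a word.}
Let $\kappa_{j+1}=(1-3d\delta_j)\kappa_j$. The limit $\kappa$ of this sequence is $1-O(\delta)$. To each $j$-word $w$ we give an ordered list of
$$n(w)=\lceil\kappa_j\varphi(w)/v_j\rceil$$
cells of level $j$ in $Q_j$, the lists being disjoint. For $j=0$ we have $n(w)=1$, and the cell of $\wa$ is the one on which the door $0$ acts. For $j\geq 1$ there is enough room, since the total volume is at most $4\kappa_0/t_j+N_jv_j\leq s_j^d$. We identify $Q_{j+1}$ with $U_j$ through the door.

Let $w$ be a $j$-word. We list the cells of level $j+1$ contained in the cores of its cells, first those of the first cell, then those of the second, and so on. Their total volume is at least $(1-2d\delta_j)\,n(w)v_j$. An \emph{occurrence} of $w$ is a pair $(W,i)$, where $W$ is a $(j+1)$-word whose $i$-th term is $w$. The sum of $\varphi(W)$ over the occurrences is $\varphi(w)$. So, by~\eqref{e.volumes},
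$$\sum_{(W,i)}n(W)\,v_{j+1}\leq\kappa_{j+1}\varphi(w)+C_0N_{j+1}v_{j+1}\leq(1-2d\delta_j)\,n(w)v_j .$$
We can therefore allot to each occurrence $(W,i)$ an interval of $n(W)$ consecutive cells of the list, the intervals being disjoint. We match this interval with the cells of $W$, preserving the order. In this way, each cell $c$ of $W$ and each term $i$ of $W$ determine a cell $[c,i]\subset Q_j$ of level $j+1$.

\paragraph{\bf The permutations.}
We insert two permutations in each circuit so that the following holds.
\begin{itemize}
\item[$(*)_j$] Let $c$ be a cell of a $j$-word $w$. When the core of $c$ goes down through the door $j$, it moves isometrically and comes back to this door for the first time after $|w|$ steps. It is then sent onto itself.
\end{itemize}
For $j=0$ this holds by the construction of the reservoir. The cell of $\wb$ is not moved by the door, which agrees with $|\wb|=0$.

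Assume $(*)_j$. The return isometry of a core permutes the cells of level $j+1$ that it contains. Let $[c,i]^*$ be the image of $[c,i]$. Consider the cells $c\subset U_j$ of the $(j+1)$-words, and let $k$ be the number of terms of the word of $c$. We prescribe:
\begin{itemize}
\item[--] on the descending arc of the circuit $j$, each $c$ goes to $[c,1]$, and the cells $[c,i]$ with $i\geq 2$ are fixed;
\item[--] on the ascending arc, $[c,i]^*$ goes to $[c,i+1]$ for $i<k$, and $[c,k]^*$ goes to $c$.
\end{itemize}
Both prescriptions are injective, so they extend to permutations of the cells of the container. We realize them by theorem~\ref{t.permutation}, with cores of ratio $1-\delta_{j+1}$, and we insert each of them just after the tower of the door at which its arc begins. Their cost is at most
\begin{equation}\label{e.cost}
C\delta_{j+1}^{-1}\log(1/v_{j+1})\leq C\delta_{j+1}t_{j+1}.
\end{equation}

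Let us follow the core of $c$ from the door $j+1$. After $\tau_j^-$ steps it reaches the door $j$ in the cell $[c,1]$. By $(*)_j$, it spends below this door a time equal to the length of the first term of its word. It then goes up for $\tau_j^+$ steps. If $k>1$, it reaches the upper mark in $[c,2]$, which lies outside $U_j$, so it goes down again. After the last term it reaches the upper mark in $c$. The total time is the length of the word, and $(*)_{j+1}$ holds.

Let $g$ be the map obtained after all these insertions. Their supports are disjoint and locally finite away from the limit height, so $g$ is a volume-preserving bijection.

\paragraph{\bf Regularity.}
We first apply lemma~\ref{l.spread} to the jumps and to the exchanges of the reservoir, in the towers described above. We then apply it to the doors. Along these towers $R$ is a translation, except near the reservoir, where the derivatives of its iterates are $Cq^{-1/2}$-close to the identity. At level $j$ we obtain perturbations of $C^1$-size at most $Cq_j^{-1/2}$.

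Finally we apply the lemma to the permutations, using the tower formed by the container up to the next door. Outside the towers of the jumps, the container is a translate of its initial position. By~\eqref{e.times}, this gives at least $\beta_jt_j/C$ admissible times. By~\eqref{e.cost}, the resulting perturbations have $C^1$-size at most $C\delta_{j+1}/\beta_j=C\varepsilon_j$.

All these perturbations have disjoint supports, and their sizes tend to $0$ as $j\to\infty$. Hence their product converges in the $C^1$-topology. We obtain a conservative $C^1$-diffeomorphism $f$, which is smooth away from the limit height and arbitrarily close to the identity if $\alpha$ is small and $q$ is large. It is conjugate to $g$ by a volume-preserving bijection. It remains to study $g$.

\paragraph{\bf The invariant set.}
Each cell of a $j$-word $w$ carries a tower of height $|w|$, formed by the successive positions of its core in $(*)_j$. These towers are disjoint, since they end at the first return to the door. Let $T_j$ be their union. Its volume is
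$$\vol(T_j)=(1-\delta_j)^d\sum_w|w|\,n(w)v_j .$$
We have $\sum_w|w|\varphi(w)\to1$ and $N_jt_jv_j\to0$, so this volume tends to $\kappa$. The set $T_{j+1}\setminus T_j$ is contained in the circuit $j$, whose volume is at most $C\beta_j$. It follows that the volumes of $T_{j+1}\setminus T_j$ and of $T_j\setminus T_{j+1}$ are both summable. The set $\Lambda$ of points which belong to $T_j$ for every large $j$ thus has volume $\kappa$. It is invariant up to a null set, because the volumes of the bases and of the tops of the towers tend to $0$.

\paragraph{\bf The isomorphism.}
A point of $T_k$ has a $k$-address, given by the word of its tower and by its height in this tower. By construction, this address determines the addresses of lower levels by the same rule as in $Y$. So each point of $\Lambda$ has a sequence of addresses.

Fix a $j$-word $w$ and a position in it. For a $k$-word $W$, let $o(W)$ be the number of $j$-blocks with word $w$ inside $W$. The points of $\Lambda$ with this $j$-address have volume
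$$\lim_{k\to\infty}(1-\delta_k)^d\sum_Wo(W)\,n(W)v_k=\kappa\sum_Wo(W)\varphi(W)=\kappa\,\varphi(w).$$
Here we used that the middle sum does not depend on $k$, and that $N_kt_kv_k\to0$. Hence the sequence of addresses has the same law under the normalized volume of $\Lambda$ as under $\mu$. Both $g$ and $S$ act on it by increasing the position by one, at all large levels. By proposition~\ref{p.blocks}, the addresses determine the point of $Y$. We only have to check that they also determine the point of $\Lambda$.

Fix a $j$-word $w$ and $k>j$. We now call occurrence of $w$ a $k$-word $W$ together with one of its $j$-blocks with word $w$. During this block, each cell of $W$ passes through one of the cells of $w$. Since all the allotments were made by intervals and preserve the order, an induction on $k$ gives the following: the occurrences can be ordered so that, if we run through the cells of $W$ for one occurrence after the other, the corresponding cell of $w$ never decreases.

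Therefore the cell of $w$ is constant on each occurrence, with fewer than $n(w)$ exceptions. An exceptional occurrence accounts for a volume at most $|w|\,n(W)v_k\leq C|w|/t_k$, which tends to $0$ as $k\to\infty$. So, for almost every point of $\Lambda$, the addresses determine the level of the tower of $T_j$ which contains it. These levels are cubes whose diameters tend to $0$ as $j\to\infty$. Hence the addresses separate the points of a subset of full volume in $\Lambda$.

We have proved that $g_{|\Lambda}$ is isomorphic to $S$. The image of $\Lambda$ by the conjugacy gives the required set for $f$.\qed

\subsection{Proof of theorem~\ref{t.dense}}
Consider an element of $\diff^1_\omega(M)$ with no dominated splitting. By~\cite{bdp} and the generic transitivity theorem of~\cite{bc} (see the discussion of Herman's question in the introduction of~\cite{bc}), it is a limit of conservative diffeomorphisms having a periodic point whose derivative at the period is the identity. A further small conservative perturbation makes the map linear near this orbit, in volume-preserving charts~\cite{bcf}. We obtain a diffeomorphism $f_0$ and a ball $V$ such that $V,f_0(V),\dots,f_0^{\ell-1}(V)$ are disjoint and $f_0^\ell$ is the identity on $V$, where $\ell$ now denotes the period.

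We embed $X$ in $V$ with constant Jacobian. The proof of theorem~\ref{t.main} gives a diffeomorphism $h$, supported in $V$ and arbitrarily $C^1$-close to the identity, and a set $\Lambda_1\subset V$ of positive volume on which $h$ is isomorphic to $S$. The map $f=f_0\circ h$ satisfies $f^\ell=h$ on $V$, so the sets $\Lambda_i=f^{i-1}(\Lambda_1)$, $1\leq i\leq\ell$, have the required properties.\qed

\end{document}
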